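\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Herm}{\mathrm{Herm}}

\begin{document}

\title{Split Projective Bundles and a Question of Catanese}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{A question of Catanese}\label{s:question}

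\noindent
A compact K\"ahler manifold need not deform to a projective one. One may still hope to reach a projective variety by combining deformations with the other operations of classification theory. To say which operations are allowed, let a \emph{variety} be an irreducible and reduced compact complex space. Let a \emph{family} be a proper flat holomorphic map onto a connected complex space whose fibres are normal varieties. Neither is assumed to be K\"ahler.

\begin{Def}\label{d:equiv}
Two varieties are equivalent if they are joined by a finite chain in which any two consecutive members either
\begin{itemize}
\item[(a)] are related by a dominant, generically finite meromorphic map, in one direction or the other, or
\item[(b)] are fibres of a family all of whose fibres have rational singularities.
\end{itemize}
\end{Def}

\noindent
If one admits only canonical singularities, and in (a) only bimeromorphic maps and morphisms which are \'etale in codimension one, one obtains the \emph{$\C$-Q.E.D.\ equivalence} of Catanese \cite[Definition 1.1]{Cat07}. Canonical singularities are rational, so $\C$-Q.E.D.\ equivalent varieties are equivalent in our sense. Our relation is much coarser: by (a) alone, every projective variety is equivalent to a projective space.

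\medskip
\noindent
Compact K\"ahler manifolds of dimension two \cite{Kod63a} and three \cite{Lin} deform to projective manifolds, and Hacon and Wang have recently obtained algebraic approximations of minimal K\"ahler varieties of any dimension \cite{HW26}. On the negative side, Voisin found K\"ahler manifolds which do not deform to projective ones \cite{Voi04}, then manifolds none of whose smooth bimeromorphic models does so \cite{Voi06}, and later manifolds with no projective specialization over an irreducible base \cite{Voi21}. All these examples of Voisin are nevertheless equivalent to projective varieties; see the end of Section~\ref{s:tori}. Catanese asked whether every compact K\"ahler manifold is $\C$-Q.E.D.\ equivalent to an algebraic variety \cite[Question 5]{Cat07}. Huybrechts \cite{Huy07} raised the same problem for the relation generated by deformations and bimeromorphic maps, and suggested allowing singular varieties and ramified covers as well. The answer to these questions is negative.

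\begin{thm}\label{t:main}
For every $n\geq 10$ there are infinitely many pairwise inequivalent compact K\"ahler manifolds $X$ of dimension $n$ such that every variety equivalent to $X$ has algebraic dimension zero. In particular, $X$ is not $\C$-Q.E.D.\ equivalent to an algebraic variety.
\end{thm}

\noindent
The examples are split projective bundles over tori. The use of such bundles to force line bundles on a torus to survive in a deformation is due to Demailly, Eckl and Peternell \cite{DEP05}. The use of endomorphisms to make a torus rigid and non-algebraic is due to Voisin \cite{Voi04}, who combined the two devices in \cite{Voi06}. Here the rigidity has to come from the line bundles alone, since a covering undoes quotients and a bimeromorphic map undoes blow-ups.

\medskip
\noindent
Let $V$ be a complex vector space of even dimension $g$, let $V_\Q\subset V$ be a rational structure on the underlying real space, and let $N\subset\bigwedge^2V_\Q^*$ be a subspace of dimension $k\geq1$ consisting of forms of type $(1,1)$. We call a torus $A=V/\Lambda$ \emph{admissible} if $\Lambda$ is a lattice contained in $V_\Q$. Thus $N\subset NS(A)_\Q$ for each admissible $A$.

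\medskip
\noindent
{\it Assumption $(*)$. For every admissible torus $A$ the following holds.
\begin{itemize}
\item[(i)] The real space $V$ has only finitely many complex structures for which all elements of $N$ are of type $(1,1)$.
\item[(ii)] Every proper analytic subset of $A$ has codimension at least $3$, and $A$ contains no Moishezon subvariety of positive dimension.
\item[(iii)] If $L$ is a line bundle with $0\neq c_1(L)\in N$, then $H^0(A,L)=H^1(A,L)=0$.
\item[(iv)] If a $\C$-linear automorphism $u$ of $V$ preserves $V_\Q$ and $N$, and all its eigenvalues are roots of unity, then $u=\pm1$.
\end{itemize}}

\noindent
A \emph{model} is a manifold
\[ X=\PP(\cO_A\oplus L_1\oplus\dots\oplus L_k), \]
where $A$ is admissible and $c_1(L_1),\dots,c_1(L_k)$ is a basis of $N$. It is K\"ahler, of dimension $n=g+k$. Let $\cD$ be the class of all varieties $Y$ for which there is a dominant, generically finite meromorphic map from some model to $Y$.

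\begin{thm}\label{t:class}
Under Assumption $(*)$, the class $\cD$ is a single equivalence class, and all its members have algebraic dimension zero.
\end{thm}

\begin{proof}
In Section~\ref{s:covers} we show that models have algebraic dimension zero and that $\cD$ is stable under operation (a). For a family over a disc whose fibres have rational singularities, the set of parameters with fibre in $\cD$ is open by Proposition~\ref{p:open} and closed by Theorem~\ref{t:closed}. Any two points of a connected complex space are joined by a chain of holomorphic discs, so $\cD$ is stable under (b).

It remains to join two given models. After pulling back by isogenies they lie over the same torus $A$. After replacing the $L_j$ by suitable tensor products of their powers, they have the same classes $c_1(L_j)$. Both steps are of type (a). The two models are now fibres of a smooth family over $\mathrm{Pic}^0(A)^k$.
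\end{proof}

\noindent
Theorem~\ref{t:exist} of the next section provides data satisfying $(*)$ with $g=2d$, for all $d\geq3$ and $k\in\{4,5\}$, and with infinitely many isogeny classes of tori in each case. If a model for one set of data lies in the class $\cD$ of another with the same $g$, the two Albanese tori are isogenous. So Theorem~\ref{t:main} follows. We do not decide Catanese's question in dimensions $4$ to $9$.

\section{Line bundles which rigidify a torus}\label{s:tori}

\noindent
Fix $d\geq3$. The field $K_0=\Q(\alpha)$, $\alpha^d=2$, has a real place and a complex place. Let $p$ be an odd prime which splits completely in $K_0$. Choose $\delta\in K_0$ which is negative at the real places, has valuation $1$ at one prime over $p$, and is a unit at the other primes over $p$. Then $K=K_0(\sqrt\delta)$ is totally imaginary. We write $x\mapsto x^*$ for its involution over $K_0$, and also for the conjugate transpose of a matrix.

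The algebra $K\otimes\R$ has a factor $\C$ for each real place of $K_0$. For each complex place it has a factor $\C\times\C$, on which the involution exchanges the two components. Let $J\in K\otimes\R$ be equal to $i$ in the factors of the first kind and to $(i,-i)$ in those of the second kind. Then $J^2=-1$ and $J^*=-J$. We put
\[ V_\Q=K^2,\qquad V=(K^2\otimes\R,\,J),\qquad g=2d. \]
Let $\Herm$ be the $\Q$-vector space of matrices $h\in M_2(K)$ with $h^*=h$. For $h\in\Herm$, the form
\[ E_h(x,y)=\mathrm{Tr}_{K/\Q}\big(\sqrt\delta\;y^*hx\big) \]
is alternating, and it is of type $(1,1)$ because $J^*J=1$.

\begin{thm}\label{t:exist}
For $k=4$ and $k=5$ there are $h_1,\dots,h_k\in\Herm$ such that the span $N$ of the $E_{h_j}$ has dimension $k$ and satisfies Assumption $(*)$. As $p$ varies, the admissible tori fall into infinitely many isogeny classes.
\end{thm}

\begin{proof}
We first show that \emph{every proper subfield of $K$ lies in $K_0$}. By the choice of $\delta$, an inertia group at $p$ acts on the $2d$ embeddings of $K$ through a single transposition $(\sigma\ \sigma^*)$, where $\sigma^*(x)=\sigma(x^*)$. A proper subfield $K'$ partitions the embeddings into blocks of size at least $2$, and the Galois group permutes the blocks. If the block of $\sigma$ contains an embedding other than $\sigma$ and $\sigma^*$, the transposition preserves it. So in every case the block contains $\sigma^*$, which means $K'\subset K_0$.

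Since $K_0$ is not totally real, $K$ is therefore not a CM field. Since $K_0$ has a real place, it follows that the only roots of unity in $K$ are $\pm1$.

As $J^*=-J$, there is no proper subfield $K'$ with $J\in K'\otimes\R$. Now the elements of $K$ which preserve a given subspace of $V_\Q$, or commute with a given endomorphism of $V_\Q$, form a subfield defined by rational linear equations. Hence subtori of an admissible torus $A$ correspond to $K$-subspaces of $K^2$, and $\mathrm{End}(A)_\Q=M_2(K)$. The isogeny class of $A$ thus determines $K$, which is ramified at $p$. This gives the last assertion.

All subquotients of $A$ are isogenous to powers of a $d$-dimensional torus $T$ with $\mathrm{End}(T)_\Q=K$. The torus $T$ is not algebraic, since a Rosati involution would make $K$ a CM field. By Ueno's theorem \cite[Theorem 10.9]{Uen75}, a subvariety $Z\subset A$ is invariant under a subtorus $A_1$ such that $Z/A_1$ lies in a translate of an abelian subvariety of $A/A_1$. So every subvariety of $A$ is a translate of a subtorus, and (ii) holds.

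\medskip
Next we choose the $h_j$ in such a way that
\begin{itemize}
\item[(1)] $h_1$ is invertible and the $h_1^{-1}h_j$ generate $M_2(K)$ as a $\Q$-algebra;
\item[(2)] the only elements of $GL_k(\Q)$ which preserve the $K_0$-valued quadratic form $\det(\sum x_jh_j)$ are $\pm1$;
\item[(3)] $\det(\sum x_jh_j)\neq0$ for all $x\in\Q^k\setminus\{0\}$.
\end{itemize}
Condition (1) is Zariski open on $\Herm^k$. It holds if the first four matrices are
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad
\begin{pmatrix}\alpha&0\\0&0\end{pmatrix},\quad
\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\begin{pmatrix}0&\sqrt\delta\\-\sqrt\delta&0\end{pmatrix}.
\]
For (2), note that $\Herm\otimes_\Q\C=M_2(\C)^d$. Three of these factors give three quadratic forms $q_1,q_2,q_3$ on $\C^k$, and as $(h_j)$ runs through $(\Herm\otimes\C)^k$ we get all triples of forms of rank at most $4$. Suppose that the pencil spanned by $q_1,q_2$ has exactly $k$ singular members, and that the matrix of $q_3$ in a basis diagonalizing the pencil has no zero entry. Then a common isometry is diagonal with entries $\pm1$, and all the signs agree. This condition is Zariski open, and for $k\leq5$ it is satisfied by
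\[ q_1=\sum_{j\geq2}x_j^2,\qquad q_2=x_1^2+\sum_{j\geq3}(j-2)x_j^2,\qquad q_3=\Big(\sum_j x_j\Big)^2. \]
For (3), the determinant has signature $(1,3)$ at a real place of $K_0$, and its real part has signature $(4,4)$ at a complex place. The sum of these two forms is negative definite on a $7$-dimensional subspace of $\Herm\otimes\R$. So the $k$-tuples with negative definite Gram matrix form a non-empty open subset of $(\Herm\otimes\R)^k$. Its rational points satisfy (3), and they are Zariski dense. Hence the three conditions can be met simultaneously. By (3), $\dim N=k$.

\medskip
To prove (i), observe that $E_{h_j}(x,y)=E_{h_1}(h_1^{-1}h_jx,y)$. A complex structure preserving all the $E_{h_j}$ therefore commutes with $M_2(K)$, by (1). So it lies in $K\otimes\R\simeq\C^d$, where $-1$ has finitely many square roots.

For (iii), let $0\neq E_h\in N$. By (3) this form is non-degenerate. The space $V$ is the orthogonal sum of its components at the places of $K_0$. The component at a complex place is a sum of two isotropic complex planes, so the associated Hermitian form has signature $(2,2)$ there. It thus has at least two negative eigenvalues on $V$. Finally, $H^q(A,L)=0$ whenever $q$ is smaller than the number of negative eigenvalues \cite[Theorem 3.4.5]{BL04}.

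In (iv) we have $u\in GL_2(K)$, acting on $N$ by $h\mapsto u^*hu$. The determinant of $u$ over $K$ is a root of unity, hence $\pm1$, so this action preserves $\det h$. By (2) there is a sign $\varepsilon$ with $u^*h_ju=\varepsilon h_j$ for all $j$. Then $u$ commutes with all the $h_1^{-1}h_j$. By (1) it is a scalar, and so $u=\pm1$.
\end{proof}

\noindent
\textbf{Remark.} The examples of \cite{Voi04} and \cite{Voi21}, apart from those built on two Poincar\'e bundles, are bimeromorphic to products of tori, Kummer varieties and projective spaces. The others, like those of \cite{Voi06}, come from a fibre product of two $\PP^1$-bundles over $T\times\widehat T$ by products with projective spaces, blow-ups and finite quotients. There $H_1(T\times\widehat T,\Q)=K^2$ for a totally imaginary field $K$, and the two Chern classes are traces of $K$-bilinear alternating forms. They remain of type $(1,1)$ for every complex structure in $SL_2(K\otimes\R)$. These complex structures form a connected set, which contains rational matrices. For a rational one the torus is isogenous to a power of an elliptic curve. So the fibre product deforms to a projective manifold.

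\section{Modifications, coverings and quotients}\label{s:covers}

\noindent
From now on we assume $(*)$, and $A$ denotes an admissible torus. Given line bundles $L_1,\dots,L_m$ on $A$, let $P\subset\PP(\cO_A\oplus L_1\oplus\dots\oplus L_m)$ be the complement of the $m+1$ coordinate hyperplanes. It is a principal bundle under $H=(\C^*)^m$. Our convention is that the functions of weight $\chi\in\Z^m$ on $P$ form the line bundle $L^\chi=\bigotimes L_j^{\chi_j}$ on $A$. The fibre coordinate $w_j$ is then a meromorphic section of the pull-back of $L_j^{-1}$.

If $f:Z\to A$ is a surjective holomorphic map from a variety, let $N(f)\subset NS(A)_\Q$ be the span of the classes $c_1(L)$ for which $f^*L$ has a non-zero meromorphic section.

The first lemma is a variant of Voisin's description of the subvarieties of split $\PP^1$-bundles in \cite{Voi06}.

\begin{lem}\label{l:sub}
Let $c_1(L_1),\dots,c_1(L_m)$ be linearly independent. Then no proper subvariety of $X=\PP(\cO_A\oplus L_1\oplus\dots\oplus L_m)$ both meets $P$ and maps onto $A$. Moreover $\dim N(f)\leq\dim Z-g$ for every surjective $f:Z\to A$.
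\end{lem}

\begin{proof}
Let $Z\subsetneq X$ be such a subvariety. For large $\nu$, the direct image of $\mathcal I_Z(\nu)$ is a non-zero subsheaf of a direct sum of pairwise non-isomorphic line bundles $L^\chi$, one for each monomial of degree $\nu$. Choose a minimal set of summands whose sum meets this subsheaf non-trivially. By minimality, the intersection has rank one and projects injectively to each chosen summand. Its double dual is a line bundle. Since $A$ contains no hypersurface, this line bundle is isomorphic to each chosen summand, so there is only one. Hence a monomial vanishes on $Z$ over a dense open subset of $A$, a contradiction.

For the second statement, non-zero meromorphic sections of $f^*L_1^{-1},\dots,f^*L_m^{-1}$ define a meromorphic map $Z\dashrightarrow X$ over $A$ whose image meets $P$. By the first statement it is dominant.
\end{proof}

\noindent
By this lemma and (ii), the only irreducible hypersurfaces in a model $f:X\to A$ are the $k+1$ coordinate hyperplanes. So $X$, and with it every member of $\cD$, has algebraic dimension zero. Also $N(f)=N$.

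\begin{lem}\label{l:cover}
A variety with a dominant, generically finite meromorphic map to a model is bimeromorphic to a model. The class $\cD$ is stable under operation {\rm(a)}. If $\dim Z=n$ and $f:Z\to A$ is surjective with $N\subset N(f)$, then $N(f)=N$ and $Z\in\cD$.
\end{lem}

\begin{proof}
By Stein factorization we may consider a finite normal cover of a model $X$. By purity of the branch locus, it restricts to a connected \'etale cover $P'\to P$. The group $\pi_1(P)$ is a central extension of $\Lambda$ by $\pi_1(H)=\Z^k$. Let $\Lambda'$ be the image of $\pi_1(P')$ in $\Lambda$. The action of the universal cover $\C^k$ of $H$ lifts to $P'$, and makes $P'$ a principal bundle over $V/\Lambda'$ with group $\C^k/(\Z^k\cap\pi_1(P'))\simeq(\C^*)^k$. The line bundles attached to its characters include the pull-backs of the $L^\chi$, so their classes span $N$. Thus $P'$ is the open part of a model $X'$. The map $P'\to P$ is monomial in the fibre coordinates, hence meromorphic on $X'$. As a finite normal cover of $X$ is determined by its restriction to $P$, our cover is bimeromorphic to $X'$.

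Let $Y\in\cD$. A generically finite image of $Y$ is clearly in $\cD$. If $Y_1\dashrightarrow Y$ is dominant and generically finite, some variety is generically finite over both $Y_1$ and a model, so $Y_1\in\cD$.

In the last statement, Lemma~\ref{l:sub} gives $N(f)=N$, and its proof gives a dominant map from $Z$ to a model. This map is generically finite because $\dim Z=n$.
\end{proof}

\noindent
Quotients bring in the Kummer variety of $A$. Let $G$ be a subgroup of $\{\pm1\}$, and let $q:A\to Q=A/G$ be the quotient map.

\begin{lem}\label{l:hol}
Every meromorphic map from a normal complex space to $Q$ is holomorphic.
\end{lem}

\begin{proof}
The graph is a proper modification of the source, so its fibres are Moishezon by Hironaka's Chow lemma. They embed in $Q$, hence are finite by (ii). Now apply Zariski's main theorem.
\end{proof}

\noindent
Let $f:Y\to Q$ be a surjective holomorphic map with connected fibres from a normal variety. Then $Y\times_QA$ has exactly one component which maps onto $A$. We denote its normalization by $Y'$ and the projection by $f':Y'\to A$. We call $f$ \emph{standard} if $Y'$ is bimeromorphic over $A$ to a model.

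\begin{prop}\label{p:standard}
Every normal variety $Y\in\cD$ has a standard map $f:Y\to A/G$, for suitable $A$ and $G$, such that $R^1f_*\cO_Y=0$.
\end{prop}

\begin{proof}
Take a Galois closure of a map from a model to $Y$. By Lemma~\ref{l:cover}, this gives a model $X\to A$ and a finite group $\Gamma$ of bimeromorphic self-maps of $X$ with quotient bimeromorphic to $Y$. Each $\gamma\in\Gamma$ induces an automorphism of the Albanese torus $A$. Its linear part has finite order and preserves $N$, because $N$ is the space $N(X\to A)$. By (iv) the linear part is $\pm1$, so $\gamma$ acts trivially on $H^2(A,\Z)$.

Therefore $\gamma^*w_j/w_j$ is a non-zero meromorphic section of the pull-back of some $M\in\mathrm{Pic}^0(A)$. It is holomorphic on $P$, since no hypersurface of $X$ meets $P$. Its Laurent coefficients along the fibres are sections of the bundles $M\otimes L^\chi$, and they vanish for $\chi\neq0$ by (iii). So $\gamma^*w_j/w_j$ is a trivialization of $M$. This shows that $\gamma$ is biholomorphic, preserves $P$ and commutes with $H$.

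Let $\Gamma_0\subset\Gamma$ be the subgroup acting on $A$ by translations. Those elements which act trivially on $A$ lie in $H$. Hence $P/\Gamma_0$ is a principal bundle under $H/(H\cap\Gamma_0)$ over the admissible torus $A/\Gamma_0$, and it is again the open part of a model. We may thus assume $\Gamma_0=1$. After a change of origin, $\Gamma$ acts on $A$ as a subgroup $G\subset\{\pm1\}$. The map $X/G\to A/G$ gives a meromorphic map $f:Y\dashrightarrow A/G$. By Lemma~\ref{l:hol} it is holomorphic, and it is standard by construction.

Let $\mu:\widetilde Y\to Y$ be a resolution which also dominates $X/G$. The variety $X/G$ has rational singularities and $X\to A$ is a projective bundle, so $R^1(f\mu)_*\cO_{\widetilde Y}=0$. As $Y$ is normal, $R^1f_*\cO_Y$ injects into this sheaf by the Leray spectral sequence.
\end{proof}

\section{Small deformations}\label{s:open}

\noindent
In this section the fibres are only required to be normal. Let $\cY\to B$ be a family over a connected Riemann surface, and let $\cA\to B$ be a smooth family of tori with a zero section. Let $q:\cA\to\cQ=\cA/G$ be the quotient by a subgroup $G\subset\{\pm1\}$, and let $F:\cY\to\cQ$ be a holomorphic map over $B$. We suppose that for one point $0\in B$ the torus $\cA_0=A$ is admissible and $F_0:Y_0\to A/G$ is standard. We write $t$ for a coordinate at $0$, and also for a point of $B$.

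The map $F$ is surjective, since its image is irreducible, contains $A/G$ and dominates $B$. By Nakayama's lemma, $F_*\cO_\cY=\cO_\cQ$ near $A/G$. So the Stein factorization of $F$ is trivial, and $F$ has connected fibres. In particular $F_t':Y_t'\to\cA_t$ is defined for all $t$.

\begin{prop}\label{p:family}
In this situation $\cA\simeq A\times B$ near $0$. If $\cA=A\times B$ over all of $B$, then $N(F_t')=N$ and $Y_t\in\cD$ for every $t\in B$.
\end{prop}

\noindent
The idea is to recover the line bundles from anticanonical sections. To pass from formal sections to actual ones we use the following

\begin{lem}\label{l:krull}
Let $\phi:Z\to S$ be a proper holomorphic map and $\cG$ a coherent sheaf on $Z$. Let $t$ be a holomorphic function on $S$ which vanishes at $s$ and is not a zero divisor in $\cO_Z$. If an element of $\phi_*\sHom(\cG,\cO_Z/t)_s$ lifts to $\phi_*\sHom(\cG,\cO_Z/t^m)_s$ for every $m$, then it lifts to $\phi_*\sHom(\cG,\cO_Z)_s$.
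\end{lem}

\begin{proof}
The obstruction lies in the stalk at $s$ of the relative sheaf $\mathcal{E}xt^1_\phi(\cG,\cO_Z)$, which is coherent by Grauert's theorem. It equals $t^{m-1}$ times the obstruction attached to any lift modulo $t^m$. So it vanishes by Krull's intersection theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:family}]
\emph{Step 1: the central fibre in codimension one.}
Let $X\supset P$ be a model bimeromorphic to $Y_0'$ over $A$. There is a sequence of blow-ups with smooth centres $\widehat X\to X$ such that $\mu:\widehat X\to Y_0'$ is holomorphic. Consider a bundle $P\times^H\Phi$, where $\Phi$ is a smooth complete toric variety. By Lemma~\ref{l:sub}, applied to its strata, every subvariety which maps onto $A$ is the closure of a stratum. By induction on the number of blow-ups, $\widehat X$ is therefore such a toric bundle over a non-empty Zariski open set $A^\circ\subset A$. After shrinking $A^\circ$, it contains no point of order at most $2$, and over $A^\circ$ the exceptional locus of $\mu$ is a union of strata.

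Remove this locus and all strata of codimension at least $2$. What remains is an open subset $W\subset Y_0'|_{A^\circ}$ whose complement has codimension at least $2$. The projection $h:W\to A^\circ$ is the bundle associated with $P$ and a toric variety $\bigcup_{v\in R}U_v$. Here $R$ is a finite set of primitive vectors, $U_v\simeq\C\times(\C^*)^{k-1}$, and any two of the $U_v$ meet in $H$.

The form $dz_1\wedge\dots\wedge dz_g\wedge d\log w_1\wedge\dots\wedge d\log w_k$, where the $z_i$ are linear coordinates on $V$, is globally defined on $P$. It identifies sections of $\omega_W^{-\ell}$ with functions having poles of order at most $\ell$ along $W\setminus P$. Hence
\begin{equation}\label{e:sum}
h_*\omega_W^{-\ell}=\bigoplus_{\chi\in\Pi}L^\chi,\qquad
\Pi=\{\chi\in\Z^k:\langle\chi,v\rangle\geq-\ell\text{ for all }v\in R\}.
\end{equation}
The set $\Pi$ is finite, because by normality the left-hand side is the direct image of a coherent sheaf on $Y_0'|_{A^\circ}$. We fix $\ell$ so large that $\Pi$ contains $0$ and the standard basis $e_1,\dots,e_k$.

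We claim that
\begin{equation}\label{e:hom}
\mathrm{Hom}_{A^\circ}\big(h_*\omega_W^{-\ell},\,R^1h_*\omega_W^{-\ell}\big)=0.
\end{equation}
Let $D\subset A^\circ$ be a ball over which $P$ is trivialized, and use the Stein covering by the sets $D\times U_v$. A class in $H^1(h^{-1}D,\omega_W^{-\ell})$ is given by Laurent series $c_v=\sum_\chi c_{v,\chi}w^\chi$, $v\in R$, converging on $D\times H$. It is zero if and only if there is a convergent series $c=\sum c_\chi w^\chi$ with $c_\chi=c_{v,\chi}$ whenever $\langle\chi,v\rangle<-\ell$. If both $\langle\chi,v\rangle$ and $\langle\chi,v'\rangle$ are less than $-\ell$, the difference $c_{v,\chi}-c_{v',\chi}$ defines a homomorphism $R^1h_*\omega_W^{-\ell}\to L^\chi$ on $A^\circ$, and $\chi\notin\Pi$. If all these differences vanish, take for $c_\chi$ the common value, and put $c_\chi=0$ for $\chi\in\Pi$. The resulting series converges, being dominated by the finitely many $c_v$.

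Thus $R^1h_*\omega_W^{-\ell}$ embeds in a product of line bundles $L^\chi$ with $\chi\notin\Pi$. By Hartogs' theorem and (iii) there are no non-zero maps on $A^\circ$ between $L^\chi$ and $L^{\chi'}$ for $\chi\neq\chi'$. This proves \eqref{e:hom}.

\medskip
\emph{Step 2: extension of sections.}
Put
\[ \cG=(\Omega_\cY^{n+1})^{\otimes\ell},\qquad \cE=(q^*F_*\cG^\vee)^{\vee\vee}. \]
Near $A^\circ$ the map $q$ is \'etale. There we replace $\cY$ by $\cY\times_\cQ\cA$ and keep the same letters. The family is smooth along $W$. So the sheaves $\cN_m=\cG^\vee/t^m\cG^\vee$ on $W$ satisfy $\cN_1=\omega_W^{-\ell}$ and fit into exact sequences
\[ 0\longrightarrow\cN_1\xrightarrow{\ t^m\ }\cN_{m+1}\longrightarrow\cN_m\longrightarrow0 . \]
We show by induction that the connecting maps $\partial_m:h_*\cN_m\to R^1h_*\cN_1$ vanish. If the earlier ones do, then $h_*\cN_m\to h_*\cN_1$ is surjective with kernel $t\,h_*\cN_m$. Since $t$ annihilates $R^1h_*\cN_1$, the map $\partial_m$ factors through $h_*\cN_1$. It is therefore zero by \eqref{e:hom}.

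The central fibre is normal, so by induction on $m$ the sections of $\cO_\cY/t^m$ extend uniquely across the complement of $W$. Hence $h_*\cN_m=F_*\sHom(\cG,\cO_\cY/t^m)$ on $A^\circ$. By Lemma~\ref{l:krull}, the map $F_*\cG^\vee\to h_*\cN_1$ is surjective there, and its kernel is $t\,F_*\cG^\vee$. As $F_*\cG^\vee$ has no $t$-torsion, it is locally free near $A^\circ$. So $\cE$ is locally free near $A^\circ$, and $\cE|_{A^\circ}$ is the sum \eqref{e:sum}.

\medskip
\emph{Step 3: the sheaf $\cE$ is locally free along $A$.}
Let $x\in A$, let $D\subset A$ be a small ball around $x$, and choose a frame of $\bigoplus_{\chi\in\Pi}L^\chi$ on $D$. By (ii) the set $A\setminus A^\circ$ has codimension at least $3$, so $H^1(D\cap A^\circ,\cO)=0$ by Scheja's theorem \cite{Sche61}. The frame therefore lifts to $\cE/t^m\cE$ over $D\cap A^\circ$ for every $m$. The lifted sections are homomorphisms $\cE^\vee\to\cO_\cA/t^m$, and they extend to $D$ by Hartogs' theorem. By Lemma~\ref{l:krull}, the frame lifts to sections of $\cE^{\vee\vee}=\cE$ near $x$.

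We obtain a map $\cO_\cA^{|\Pi|}\to\cE$ which is an isomorphism along $A^\circ$. The zero divisor of its determinant meets $A$ in codimension at least $3$, hence not at all. Both sheaves being reflexive, the map is an isomorphism near $x$. It follows that $\cE|_A=\bigoplus_{\chi\in\Pi}L^\chi$.

\medskip
\emph{Step 4: conclusion.}
The subbundle $L^\chi\subset\cE|_A$ defines a section of the bundle of lines in $\cE|_A$, with normal bundle $\bigoplus_{\chi'\neq\chi}L^{\chi'-\chi}$. This has vanishing $H^1$ by (iii). By Kodaira's stability theorem \cite{Kod63b}, the section extends to the nearby fibres. So for small $t$ the bundle $\cE_t=\cE|_{\cA_t}$ contains a line subbundle of class $c_1(L^\chi)$, for each $\chi\in\Pi$. These classes span $N$, which therefore remains of type $(1,1)$. By (i), the complex structure of $\cA_t$ is constant near $0$.

Now let $\cA=A\times B$. Being reflexive, $\cE$ is flat over $B$ and its restrictions $\cE_t$ are torsion free. Fix $\chi\in\Pi$. By semicontinuity, the pairs $(t,M)$ with $c_1(M)=c_1(L^\chi)$ and $\mathrm{Hom}(M,\cE_t)\neq0$ form a closed analytic subset of the product of $B$ with a compact component of $\mathrm{Pic}(A)$. Its image in $B$ is analytic and contains a neighbourhood of $0$, so it is all of $B$.

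For any $t$ we thus have non-zero maps $M_\chi\to\cE_t$ with $c_1(M_\chi)=c_1(L^\chi)$. The sheaves $\cE$ and $q^*F_*\cG^\vee$ agree outside codimension $2$, hence at the general point of $A\times\{t\}$. So these maps give non-zero meromorphic sections of $\omega^{-\ell}\otimes F_t'^*M_\chi^{-1}$ on $Y_t'$. Dividing the section for $\chi=0$ by those for $\chi=e_j$, we get $N\subset N(F_t')$. By Lemma~\ref{l:cover}, $N(F_t')=N$ and $Y_t'\in\cD$. Hence $Y_t\in\cD$.
\end{proof}

\begin{prop}\label{p:open}
Let $\cY\to\Delta$ be a family over a disc with $Y_0\in\cD$. After shrinking $\Delta$, there is a holomorphic map $F:\cY\to(A/G)\times\Delta$ over $\Delta$ with $F_0$ standard, and all fibres lie in $\cD$.
\end{prop}

\begin{proof}
Let $f:Y_0\to Q=A/G$ be given by Proposition~\ref{p:standard}. We have $f_*\cO=\cO$ and $R^1f_*\cO=0$. Under these two conditions, a small deformation of the source maps to a flat deformation of the target \cite[Proposition 11.4]{KM92}. So $f$ extends to a map $\cY\to\cQ$, where $\cQ$ is a deformation of $Q$.

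If $G=1$, then $\cQ$ is a family of tori, and we choose a section. If $G\neq1$, the singularities of $Q$ are isolated quotient singularities of dimension at least $3$, and these are rigid \cite{Schl71}. So $\cQ$ is locally trivial, and the double cover $A\to Q$ extends to a smooth family of tori $\cA\to\Delta$ with an involution. With a fixed section as origin, the involution is $-1$. In both cases Proposition~\ref{p:family} applies.
\end{proof}

\section{Limits of deformations}\label{s:closed}

\noindent
It remains to show that $\cD$ is closed under limits. We have no K\"ahler metric to bound volumes, so the map to $A/G$ will be extended by means of its differential. This is the only place where the singularities have to be rational.

\begin{thm}\label{t:closed}
Let $\cY\to\Delta$ be a family whose fibres have rational singularities. If $0$ lies in the closure of $S=\{t:Y_t\in\cD\}$, then $Y_0\in\cD$.
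\end{thm}

\noindent
We use two facts about rational singularities. First, $\cY$ itself has rational singularities by Elkik's theorem \cite{Elk78}. Its proof by Grauert--Riemenschneider vanishing and Nakayama's lemma, as in \cite[11.15]{Kol97}, applies unchanged to complex spaces. Second, by Kebekus and Schnell \cite[Corollary 1.8]{KS21}, a holomorphic form on the smooth locus of a complex space with rational singularities extends holomorphically to any resolution. We also need the following

\begin{lem}\label{l:forms}
Let $\pi:\cW\to B$ be a proper holomorphic map from a manifold onto a disc, with connected and reduced fibres. Let $D$ be either empty or a fibre with normal crossings, and let $c\in H^1(\cW\setminus D,\C)$. Suppose that over some non-empty open subset of $B$ the class $c$ is represented by a closed holomorphic $1$-form. Then $c$ is represented by a closed form in $H^0(\cW,\Omega^1(\log D))$.
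\end{lem}

\begin{proof}
The logarithmic de Rham complex computes the cohomology of $\cW\setminus D$ \cite[3.1.8]{Del71}. So the only obstruction is the image of $c$ in $H^1(\cW,\cO)=H^0(B,R^1\pi_*\cO)$, and this section vanishes on an open set. The sheaf $R^1\pi_*\cO$ is torsion free, because holomorphic functions on the fibres are constant. Hence the section is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:closed}]
The set $S$ is open by Proposition~\ref{p:open}. We may shrink $\Delta$ and make base changes $t\mapsto t^m$ without affecting the hypothesis or the conclusion. In particular we may assume that $H^1(\cY,\Q)\to H^1(Y_0,\Q)$ is surjective. We write $\Delta^*=\Delta\setminus\{0\}$.

\medskip
\emph{Step 1: extending the double cover.}
Let $\widetilde\cY\to\cY$ be a resolution. We may assume that it resolves every $Y_t$ with $t\neq0$. For $t\in S\setminus\{0\}$, the fibre $\widetilde Y_t$ is bimeromorphic to a quotient $X/G$ as in Proposition~\ref{p:standard}. The form $\Theta=dz_1\wedge\dots\wedge dz_g$ is $G$-invariant because $g$ is even, and it spans $H^0(\widetilde Y_t,\Omega^g)$. So the direct image of $\Omega^g_{\widetilde\cY/\Delta}$ has rank one. After shrinking $\Delta$, it has a section $\tau$ which is non-zero on every $\widetilde Y_t$ with $t\neq0$. Let $Z\subset\widetilde\cY$ be the union of the central fibre and the zero set of $\tau\wedge dt$.

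Let $U\subset S\setminus\{0\}$ be a small disc and $F:\cY_U\to(A/G)\times U$ a map as in Proposition~\ref{p:open}, with $G\neq1$. We claim that the normalized double cover of $\widetilde\cY_U$ induced by $A\to A/G$ is \'etale outside $Z$. By purity it suffices to look at a component of the branch divisor, which maps to a singular point of $A/G$. Let $v=0$ be a local equation of the ramification divisor. Coordinates $z_i$ centred at the corresponding point of $A$ are divisible by $v$, so the pull-back of $\Theta$ is divisible by $v^{g-1}$. As $g\geq3$, the form induced by $\Theta$ on $\widetilde\cY_U$ vanishes along the branch divisor. Since $\tau\wedge dt$ is a holomorphic multiple of $\Theta\wedge dt$, the claim follows.

After shrinking, $\widetilde\cY\setminus Z\to\Delta^*$ is a topological fibre bundle whose fibre has the homotopy type of a finite complex. The fibre has finitely many connected \'etale double covers. After a base change they all extend to $\widetilde\cY\setminus Z$, and then to finite normal covers by the Grauert--Remmert theorem. We apply semistable reduction \cite{KKMS73} simultaneously to $\widetilde\cY$ and to these finitely many covers, and shrink $\Delta$ once more.

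Only now do we choose $t_0\in S\setminus\{0\}$, a small disc $U$ around $t_0$, and a map $F:\cY_U\to(A/G)\times U$ with $F_{t_0}$ standard. Among the semistable families just constructed there is one, $\cW\to\Delta$, with the following properties.
\begin{itemize}
\item[--] $\cW$ is a manifold, the fibres $W_t$ are smooth and connected for $t\neq0$, and $W_0$ is a reduced divisor with simple normal crossings.
\item[--] There is a proper map $\cW\to\cY$ over $\Delta$ which is generically finite of degree $|G|$.
\item[--] $F$ lifts to a holomorphic map $\varphi_U:\cW_U\to A$ whose restriction to $W_{t_0}$ is standard.
\item[--] If $G\neq1$, the covering involution $\iota$ acts bimeromorphically on $\cW$, and $\varphi_U\circ\iota=-\varphi_U$.
\end{itemize}
Put $\cW^*=\cW\setminus W_0$. The group $\pi_1(\cW^*)$ is generated by $\pi_1(W_{t_0})$ and a small loop around a component of $W_0$. Hence $\pi_1(W_{t_0})\to\pi_1(\cW)$ is surjective.

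\medskip
\emph{Step 2: the monodromy on $H^1$ is trivial.}
Let $B$ be the universal cover of $\Delta^*$, with a chosen lift of $U$. The pulled-back family $\cW_B$ is homotopy equivalent to $W_{t_0}$. So the class of the $V$-valued form $d\varphi_U$ extends to $\cW_B$, with periods in $\Lambda$. By Lemma~\ref{l:forms} it is represented by a closed holomorphic form. Integrating this form gives a holomorphic map $\varphi:\cW_B\to A$, which we may take equal to $\varphi_U$ on $W_{t_0}$. By Proposition~\ref{p:family}, every $\varphi_t:W_t\to A$ is surjective and satisfies $N(\varphi_t)=N$.

Let $t_1\in B$ be the translate of $t_0$ by a generator of the deck group. Then $\varphi_{t_0}$ and $\varphi_{t_1}$ are defined on the same manifold, and the first is its Albanese map. So $\varphi_{t_1}=u\circ\varphi_{t_0}$ up to a translation, where $u$ is $\C$-linear and acts on $\Lambda=H_1(W_{t_0},\Z)$ as the monodromy or its inverse. Since $N(\varphi_{t_0})=N(\varphi_{t_1})=N$, the automorphism $u$ preserves $N$. It is unipotent because $\cW$ is semistable \cite[2.21]{Ste76}. By (iv), $u=1$. (Voisin excludes unipotent monodromy by a similar rigidity argument in \cite{Voi21}.)

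The class of $d\varphi_U$ therefore extends to $\cW^*$. By Lemma~\ref{l:forms} it is represented by a closed $V$-valued form $\theta$ on $\cW$ with logarithmic poles along $W_0$. Its residue along each component of $W_0$ is a constant vector, and $\theta|_{W_t}=d\varphi_t$ for $t\neq0$.

Call a component of $W_0$ \emph{principal} if it dominates $Y_0$. If $G=1$ there is just one principal component, and we subtract a constant multiple of $dt/t$ to make the residue there zero. If $G\neq1$, we replace $\theta$ by $\frac12(\theta-\iota^*\theta)$, which is again logarithmic. Neither change affects the restrictions $\theta|_{W_t}$.

\medskip
\emph{Step 3: the principal residues vanish.}
We only have to treat the case $G\neq1$. We first show that $Y_{0,\reg}$ carries no non-zero closed holomorphic $1$-form. Such a form would extend to a resolution $\widetilde Y_0$ and give a non-zero class in $H^1(\widetilde Y_0,\C)$. As the singularities are rational, the exponential sequence gives $H^1(\widetilde Y_0,\C)=H^1(Y_0,\C)$. Now a class in $H^1(Y_0,\C)$ extends to $\cY$. Its pull-back to $W_{t_0}$ is $\iota$-invariant, hence zero, because $\iota$ acts by $-1$ on $H^1(W_{t_0},\C)$. So its pull-back to $\cW$ is zero as well. In particular it vanishes on a principal component, which is generically finite over $\widetilde Y_0$. Thus the class is zero, as required.

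Suppose that $\theta$ has a residue $r\neq0$ along a principal component. Choose linear coordinates on $V$ with $r=(1,0,\dots,0)$, and write $\theta=(\theta_1,\dots,\theta_g)$. The forms $\theta_1\wedge\theta_j$ and $\Theta=\theta_1\wedge\dots\wedge\theta_g$ are $\iota$-invariant. So they descend to holomorphic forms on $\cY_\reg\setminus Y_0$.

At a general point of our component the map $\cW\to\cY$ is \'etale, since $W_0$ is reduced. There $\theta_1-dt/t$ and $\theta_2,\dots,\theta_g$ are holomorphic. Hence $\theta_1\wedge\theta_j$ has at most a logarithmic pole along $Y_{0,\reg}$. Its residue is a closed holomorphic $1$-form on $Y_{0,\reg}$, locally equal to the restriction of $\theta_j$. This residue must vanish. For $j\geq2$ we can therefore write locally $\theta_j=d(ty_j)$ with $y_j$ holomorphic. It follows that $\Theta$ is divisible by $t^{g-2}$ near the general point of $Y_0$.

So $\Theta/t$ is holomorphic on $\cY_\reg$. By the theorem of Kebekus and Schnell it extends to a resolution of $\cY$, and hence it is holomorphic on $\cW$. Fix a Hermitian form $\eta$ on $\cW$. The volumes of the fibres $W_t$ are bounded near $t=0$, so
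\[ I(t)=\int_{W_t}i^{g^2}\,\Theta\wedge\overline\Theta\wedge\eta^k=O(|t|^2). \]
On the other hand, $\Theta|_{W_t}=\varphi_t^*(dz_1\wedge\dots\wedge dz_g)$. By Fubini's theorem, $I(t)$ is a fixed positive multiple of the average over $x\in A$ of the volume of $\varphi_t^{-1}(x)$. For general $x$ this fibre is a non-empty compact analytic set of dimension $k$, and for small $t$ it lies in a fixed compact subset of $\cW$. By Lelong's inequality its volume is bounded below by a positive constant independent of $t$ and $x$. This is a contradiction.

\medskip
\emph{Step 4: conclusion.}
Let $r_a$ be the residue of $\theta$ along the component $D_a$ of $W_0$. The class of $\sum r_aD_a$ in $H^2(\cW,V)$ is zero. By Steps 2 and 3, only non-principal components occur in this sum. They are exceptional for the bimeromorphic part of the Stein factorization of $\cW\to\cY$. By the negativity lemma \cite[Lemma 1.3]{Wan21}, an exceptional real divisor which is numerically trivial on the contracted curves is zero. Applying this to the real coordinates of the $r_a$, we find that all residues vanish.

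So $\theta$ is holomorphic on $\cW$. Its periods lie in $\Lambda$, because $\pi_1(\cW)$ is generated by loops in $W_{t_0}$. Hence $\theta=d\psi$ for a holomorphic map $\psi:\cW\to A$ which agrees with $\varphi_U$ on $W_{t_0}$. If $G\neq1$, then $\psi\circ\iota+\psi$ is constant and vanishes on $W_{t_0}$. In both cases $\psi$ descends to a meromorphic map $\cY\dashrightarrow A/G$, which is holomorphic by Lemma~\ref{l:hol}. Its restriction to $Y_{t_0}$ is the standard map $F_{t_0}$. Proposition~\ref{p:family}, applied over the whole disc, now gives $Y_0\in\cD$.
\end{proof}

\end{document}
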